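# Nonlinear stability of supersymmetric compactifications with three large space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a compact Ricci-flat manifold with a parallel spinor on some cover, such as a Calabi–Yau or $G_2$ manifold. Andersson, Blue, Wyatt and Yau proved that $\mathbb R^{1+n}\times K$ is a stable solution of the Einstein vacuum equations when $n\ge9$, for data that are Schwarzschild outside a compact set. They conjectured stability for $n\geq 3$. We prove it for every $n\ge3$, for their class of data and also for Kerr exteriors.

## 1. Introduction

Let $(K,k)$ be a closed connected Ricci-flat manifold of dimension $d$. Then $\hat g=\eta+k$ is a vacuum metric on $\mathbb R^{1+n}\times K$. Penrose [P] argued that such spacetimes should be classically unstable. The best previous stability results are the following.

- Andersson, Blue, Wyatt and Yau [ABWY] proved stability for $n\ge9$ when a cover of $K$ has a parallel spinor. Their data are Schwarzschild outside a compact set, and their decay rate is $t^{-(n-2)/4}$. They conjectured stability for $n\ge3$ and singled out the physical case $n=3$.
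- For $n=3$, Wyatt [W] treated torus-independent perturbations when $K$ is a flat torus. Huneau, Stingo and Wyatt [HSW] treated $K=S^1$ with general asymptotically flat data.

To my knowledge, stability was not known for any non-flat $K$ with $n\le8$.

Put $\mathcal L=-\nabla^A\nabla_A-2\mathring R$, where $A$ is an index on $K$ and $(\mathring Rh)_{\alpha\beta}=R_{\alpha\gamma\beta\delta}h^{\gamma\delta}$. We assume:

**(A)** $\mathcal L\ge0$ on symmetric 2-tensors on $K$.

**(B)** Every such tensor in $\ker\mathcal L$ is tangent to a smooth curve of Ricci-flat metrics through $k$.

An *$\epsilon$-exterior* is a time-independent vacuum metric $g_{\rm ext}$ on $\{r=|x|\ge r_0\}\subset\mathbb R^{1+n}$ such that, for $j\le N_*$,
$$\Big|\partial^j\Big(g_{\rm ext}-\eta-\frac{2M}r(dt^2+dx^2)\Big)\Big|\le\epsilon r^{-2-j},\quad |M|\le\epsilon\qquad(n=3),$$
$$|\partial^j(g_{\rm ext}-\eta)|\le\epsilon r^{2-n-j}\qquad(n\ge4).$$
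Schwarzschild and Kerr metrics with small parameters are examples.

**Theorem.** *Let $n\ge3$ and $r_0\ge2$, and let $K$ satisfy (A) and (B). There are $N_*$, $C$ and $\epsilon_0>0$ such that the following holds for $\epsilon\le\epsilon_0$.*

*Take smooth vacuum data on $\mathbb R^n\times K$ that agree for $r\ge r_0$ with the data of $g_{\rm ext}+k$, for some $\epsilon$-exterior. Suppose that on $\{r\le2r_0\}$ they are $\epsilon$-close in $H^{N_*}$ to the data of $\hat g$. Then their maximal globally hyperbolic development is causally geodesically complete.*

*Its future half is $[t_0,\infty)\times\mathbb R^n\times K$ with a metric $\hat g+u+v$, where $u(t,x)\in\ker\mathcal L$ and $v(t,x)\perp\ker\mathcal L$. For $n=3$,*
$$|u|\le C\epsilon\,t^{-1}\log t,\qquad |v|\le C\epsilon\,t^{-3/2},$$
*and the components of $u$ with an index on $K$ are bounded by $C\epsilon t^{-1}$. For $n\ge4$, $|u|+|v|\le C\epsilon t^{-(n-1)/2+1/100}$. The same holds to the past.*

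**Corollary.** *The conclusion holds for all $n\geq3$ whenever a cover of $K$ is spin and has a nonzero parallel spinor.*

Indeed, such a $K$ has a finite normal cover with a parallel spinor [AKWW, proof of Proposition 2]. This cover satisfies (A) by [DWW, Theorem 1.1] and (B) by [AKWW, Corollary 4 and its proof]. Our construction commutes with isometries of the internal space, so the solution descends to $K$.

As in [ABWY], the data are prescribed exactly near spatial infinity. General asymptotically flat tails are not treated here.

**Method.** The massless part $u$ solves wave equations, and $v$ solves infinitely many Klein–Gordon equations. When $K$ is curved, $u$ need not be parallel. Both systems then contain products $uv$ with no derivative on $u$.

Dong [D] handled such products in a semilinear model, building on [Ts, DW]. His idea is to remove them from the wave equation by a quadratic substitution, and to control the scaling derivative of the wave component alone by a conformal-type energy. This idea drives our proof; see (2.7) and Lemma 4.

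Two further difficulties arise. Terms $u^2$ could appear in the wave equation, and (B) shows that they cancel. Also, $v^2$ forces $u\sim t^{-1}$, so $u$ acts on $v$ at long range. We use a gauge that follows the moduli of $K$. It makes this action symmetric, so the amplitude of $v$ does not grow.

We also use hyperboloids and ODEs along rays [Kl, LM], the weak null structure of [LR], and conjugation to hyperbolic space [Ta]. Counting a Lorentz field as several derivatives comes from [IP]. Our gauge is related to the shadow gauge of [AM].

Until Section 8, $n=3$.

## 2. The equations

Indices $a,b$ refer to $\mathbb R^{1+3}$, capital indices to $K$, and Greek indices to the product. We write $\nabla$ for the connection of $\hat g$, $\partial$ for Minkowski derivatives, and $\Box=\eta^{ab}\partial_a\partial_b$.

A symmetric tensor is viewed as a function of $(t,x)$ with values in sections over $K$. Norms and the $L^2(K)$ product $(\cdot,\cdot)$ use the metric $dt^2+dx^2+k$. Let $\Pi$ be the orthogonal projection onto the finite-dimensional space $V_0=\ker\mathcal L$ of *zero modes*. By (A), $\mathcal L$ is coercive on $V_0^\perp$. Write
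$$h=g-\hat g,\qquad H=g^{-1}-\hat g^{-1},\qquad u=\Pi h,\qquad v=\Pi^\perp h .$$
Let $u^\flat$ consist of the components $u_{aA}$ and $u_{AB}$.

### Zero modes

**Lemma 1.** *Let $u\in V_0$.*

1. *The $u_{ab}$ are constant on $K$, the $u_{aA}$ are parallel one-forms, and $u_{AB}$ is divergence-free with constant trace.*
2. *Contracting any slot of $\nabla_Au_{BC}$ with a parallel vector field $\xi$ on $K$ gives zero.*
3. *There is a curve of translation-invariant vacuum metrics $g_\tau=\hat g+\tau u+O(\tau^2)$ whose connection is that of $\eta+k_\tau$, with $k_\tau$ Ricci-flat.*

*Proof.* (1) On the first two blocks $\mathcal L$ is the rough Laplacian. On the third it commutes with trace and divergence, so the trace is constant and the divergence is parallel. A parallel form is orthogonal to every divergence, so the divergence vanishes.

(2) Here we use only the block $u_{AB}$. Curvature annihilates $\xi$, so $\xi^Bu_{BC}$ is harmonic, hence parallel. Choose Ricci-flat $k_\tau$ with $\dot k=u$. By Hodge theory and Bochner's theorem, $\xi$ extends to a smooth family $\xi_\tau$ of $k_\tau$-parallel fields. Differentiating $\mathrm{Lie}_{\xi_\tau}k_\tau=0$ gives $\nabla_\xi u+\mathrm{Lie}_{\dot\xi}k=0$. The first term lies in $\ker\mathcal L$, and the second is orthogonal to $\ker\mathcal L$ by (1). Both therefore vanish.

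(3) Let $\alpha_{a,\tau}$ be the $k_\tau$-harmonic form cohomologous to $u_{aA}$. The metric
$$g_\tau=(\eta_{ab}+\tau u_{ab})dx^adx^b+2\tau\,dx^a\alpha_{a,\tau}+k_\tau$$
is parallel for the connection of $\eta+k_\tau$. It therefore has that connection and is Ricci-flat. ∎

### The gauge

Let $\dot\Gamma[u]^A_{BC}=\frac12(\nabla_Bu^A_C+\nabla_Cu^A_B-\nabla^Au_{BC})$, with all other components zero. Define
$$W(h)^\gamma=g^{\alpha\beta}\big(\Gamma[g]-\Gamma[\hat g]-\dot\Gamma[\Pi h]\big)^\gamma_{\alpha\beta},\qquad \mathcal R(h)=-2\,\mathrm{Ric}(g)+\mathrm{Lie}_{W(h)}g .$$
By Lemma 1, $k^{BC}\dot\Gamma[u]^A_{BC}=0$. Hence
$$\hat g_{\beta\gamma}W(h)^\gamma=\nabla^\alpha h_{\alpha\beta}-\tfrac12\nabla_\beta\operatorname{tr}h+h*\nabla h+h*\nabla_Ku. \tag{2.1}$$
Here $*$ denotes contractions with coefficients smooth in $h$. The standard formula for the reduced Ricci tensor (see [ABWY, §2]) gives $\mathcal R(h)=\Box h-\mathcal Lh+\mathcal N(h)$, where
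$$\mathcal N(h)=H^{\alpha\beta}\nabla_\alpha\nabla_\beta h+\nabla h*\nabla h+\mathrm{Rm}*h*h-\mathrm{Lie}_Yg,\qquad Y^A=H^{BC}\dot\Gamma[u]^A_{BC}. \tag{2.2}$$
The curvature term is the nonlinear part of $-g^{\gamma\delta}(g_{\alpha\lambda}R^\lambda{}_{\gamma\beta\delta}+g_{\beta\lambda}R^\lambda{}_{\gamma\alpha\delta})$.

Sort the quadratic part of $\mathcal N$ by the number of Minkowski derivatives:
$$-h^{ab}\partial_a\partial_bh+Q_2(\partial h,\partial h)+Q_1(h,\partial h)+Q_0(h,h). \tag{2.3}$$
These bilinear maps are Poincaré covariant, and we take $Q_0$ and $Q_2$ symmetric. The map $Q_2$ is algebraic, while $Q_0$ and $Q_1$ involve derivatives on $K$.

**Lemma 2.** *Let $u,u'$ take values in $V_0$, and $v$ in $V_0^\perp$.*

*(a) $Q_0(u,u')$ and $Q_1(u,\partial u')$ depend only on $u^\flat$ and $u'^\flat$. Both are annihilated by $\Pi$.*

*(b) $Q_1(u,\partial v)=-2u^{aA}\nabla_A\partial_av$, and this lies in $V_0^\perp$. Also $2Q_0(u,v)=-B(u)v$, where $B(u)$ is a second-order differential operator on $K$. There is a symmetric bundle endomorphism $J(u)$ such that $B(u)+J(u)\mathcal L$ is symmetric. Both $B$ and $J$ are linear in $u$.*

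*Proof.* (a) In (2.2), the only term that could involve the $ab$ block of either argument is $\nabla_Au_{BC}*\partial u'_{ab}$. The output has only two indices, so two of $A,B,C$ are contracted with each other. This gives zero by Lemma 1(1).

Now pair $Q_1(u,\partial u')$ with a third zero mode. Each term is a complete contraction of three zero modes, exactly one of which carries a $K$-derivative. That factor vanishes unless it has the form $\nabla_Au_{BC}$. By Lemma 1, its indices cannot be contracted with each other or with parallel forms. So both other factors must be 2-tensors on $K$. There would then be seven internal indices, which cannot be completely contracted. Thus $\Pi Q_1(u,\partial u')=0$.

For constant $u$, put $h_\tau=g_\tau-\hat g=\tau u+\tau^2h_2+O(\tau^3)$. Lemma 1(3) gives
$$\Gamma[g_\tau]-\Gamma[\hat g]-\dot\Gamma[\Pi h_\tau]=O(\tau^2). \tag{2.4}$$
Thus $W(h_\tau)=\tau^2W_2+O(\tau^3)$ for a vector field $W_2$ on $K$. The $\tau^2$ coefficient of $\mathcal R(h_\tau)$ gives $-\mathcal Lh_2+Q_0(u,u)=\mathrm{Lie}_{W_2}k$. Apply $\Pi$ and polarize.

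(b) Adding a multiple of $v$ to $h_\tau$ does not change $\Pi h_\tau$. By (2.4), along this variation $W$ agrees up to $O(\tau^2)$ with the usual wave gauge vector relative to $g_\tau$. So, up to $O(\tau^2)$, the linearization of $\mathcal R$ at $h_\tau$ in the direction $v$ is the Lichnerowicz wave operator of $g_\tau$:
$$g_\tau^{ab}\partial_a\partial_bv+2g_\tau^{aA}\nabla^\tau_A\partial_av-\mathcal L_\tau v,\qquad \mathcal L_\tau=-g_\tau^{AB}\nabla_A^\tau\nabla_B^\tau-2\mathring R_\tau .$$
Differentiating at $\tau=0$ gives the two formulas, with $B(u)=\partial_\tau\mathcal L_\tau|_{\tau=0}$. The term $Q_1(u,\partial v)$ lies in $V_0^\perp$ by Lemma 1(2) and integration by parts.

Let $\vartheta_\tau$ be the $g_\tau$-unit multiple of $dt$. The Riemannian metric $g_\tau+2\vartheta_\tau^2$ is parallel, and curvature annihilates $\vartheta_\tau$. So $\mathcal L_\tau$ is symmetric for the $L^2$ product defined by this metric and $d\mathrm{vol}_{k_\tau}$. Write that product as $((1+\tau J(u)+O(\tau^2))\cdot,\cdot)$ and differentiate the symmetry relation. ∎

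### The exterior and local theory

Put $t_0=4r_0$. Replace the time coordinate $t'$ of $g_{\rm ext}$ by $t$, where $t'=t-t_0+2M\log(t/t_0)$. In the new coordinates, for $t\geq t_0$, set
$$h_0=\chi(r/t)(g_{\rm ext}-\eta),\qquad W_0=W(h_0).$$
Here $\chi$ is smooth, equals $0$ below $1/4$, and equals $1$ above $1/2$. Then
$$h_0=\chi(r/t)\Big(\frac{2M}r(dt^2+dx^2)-\frac{4M}tdt^2\Big)+O(\epsilon t^{-2}), \tag{2.5}$$
and each derivative gains a factor $t^{-1}$. With $\ell=\partial_t+\partial_r$, the $\ell\ell$ component of the leading term vanishes on $t=r$.

We solve
$$\Box h-\mathcal Lh+\mathcal N(h)=F_0:=\mathrm{Lie}_{W_0}g. \tag{2.6}$$
At $t=t_0$, give $g$ the lapse and shift of $\hat g+h_0$. The geometric data and the condition $W(h)=W_0$ determine the remaining Cauchy data.

The terms containing $\Pi$ are local in $(t,x)$. They are of lower order because $\Pi$ is smoothing. The usual local existence, uniqueness and continuation theory therefore applies on regions $\Omega\times K$.

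Equation (2.6) says $2\,\mathrm{Ric}(g)=\mathrm{Lie}_{W-W_0}g$. As usual, the Bianchi identity gives a homogeneous wave equation for $W-W_0$, and the constraints make its Cauchy data vanish. So $W(h)=W_0$ and $g$ is a vacuum metric.

The tensor $h_0$ solves (2.6) for $r\ge t/2$. By (2.5), the surface $t-r-1/t=2$ is spacelike for $\hat g+h_0$: its conormal has square at most $-2t^{-2}+O(\epsilon t^{-2})$. Uniqueness gives $h=h_0$ for $t-r\le2$.

Let $s=\sqrt{t^2-r^2}$ and $s_0=t_0$. It remains to work in
$$\mathcal C=\{t-r\ge1,\ s\ge s_0\}.$$
For large $N_*$, local theory gives the solution up to $s=s_0+1$, with $O(\epsilon)$ bounds on all derivatives used below.

### Two substitutions

We write $[f_1,\dots,f_j]$ for a finite sum of covariant multilinear expressions in the $f_i$, possibly involving $\Pi$, $\Pi^\perp$ and $\mathcal L^{-1}$. Each occurrence of $h$, $u$ or $v$ carries at most two derivatives. Cubic brackets may have coefficients smooth in $h$.

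By Lemma 2, the projection of (2.6) onto $V_0$ is
$$\Box u=u^{ab}\partial_a\partial_bu-\Pi Q_2(\partial u,\partial u)+\Pi B(u)v+[\partial u,v]+[v,v]+[h,h,h]+\Pi F_0 .$$
Following [D], put $U=u-\Pi B(u)\mathcal L^{-1}v$. Since $\Box v=\mathcal Lv+\Pi^\perp(F_0-\mathcal N)$, the term $\Pi B(u)v$ cancels:
$$\Box U=u^{ab}\partial_a\partial_bu-\Pi Q_2(\partial u,\partial u)+[\partial u,v]+[v,v]+[h,h,h]+F_1. \tag{2.7}$$
Here $F_1=\Pi F_0-\Pi B(u)\mathcal L^{-1}\Pi^\perp F_0$.

For the massive part, put $w=v-\mathcal L^{-1}Q_0(u,u)$. This is well defined by Lemma 2(a), and
$$\big(\Box-\mathcal L-u^{ab}\partial_a\partial_b-2u^{aA}\nabla_A\partial_a-\Pi^\perp B(u)\big)w=[\partial u,h]+[v,v]+[h,h,h]+\Pi^\perp F_0. \tag{2.8}$$

## 3. Notation and linear estimates

Set $q=s^2/t$ and $\mu=t/s$. In $\mathcal C$,
$$q\approx t-r,\qquad 1\le q\le s\le t\le s^2,\qquad \mu^2=t/q .$$
From now on $|f|$ is the $L^2(K)$ norm. We write $\|f\|=\|f\|_s$ for the $L^2(dx)$ norm of $|f|$ on the hyperboloid of parameter $s$ in $\mathcal C$. All norms on $V_0$ are equivalent, so $K$-derivatives of zero modes cost nothing.

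Let $Z$ range over the rotations and the boosts $L_i=x^i\partial_t+t\partial_i$. Put
$$S=t\partial_t+r\partial_r,\qquad \underline\partial_i=t^{-1}L_i,\qquad |\bar\partial f|=|\underline\partial f|+(q/t)|\partial f|,$$
acting on components. We have
$$q\partial_t=S-(x^i/t)L_i,\qquad \Box=-(q/t)\partial_t^2+\underline\partial_i\partial_i-(x^i/t)\underline\partial_i\partial_t.$$
Consequently
$$q|\partial f|+t|\bar\partial f|\lesssim|Sf|+|Zf|,\qquad |\Box f|\lesssim|\bar\partial\partial f|\lesssim|\Box f|+|\underline\partial\partial f|. \tag{3.1}$$

A *word* is a product $D=\partial^jZ^m$ of $j$ translations and $m$ Lorentz fields, acting by Lie derivatives. These differ from derivatives of components by constant matrices. Words commute with $\nabla$, $\Box$, $\mathcal L$ and $\Pi$, and obey the Leibniz rule on the covariant expressions above. Define
$$|D|=j+3m,\qquad\omega_D=s^{-\sigma m},$$
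$$|f|_p=\sum_{|D|\le p}\omega_D\|Df\|_{H^{p-|D|}(K)},\qquad|f|_p^+=|f|_p+|\nabla f|_p .$$

Fix $N\ge2d+50$ with $N\equiv2\pmod3$, and put $N_0=N-21$. Then:

- a word of order $N$ contains at least two translations;
- a word of order at most $N_0$ without translations has order at most $N_0-2$.

The letter $\kappa$ denotes a multiple $C(N)\sigma$ that may change from line to line. Fix $\sigma>0$ so small that always $\kappa\le1/100$. Implicit constants may depend on $K$, $r_0$, $N$ and $\sigma$.

The weights $\omega_D$ are multiplicative under the Leibniz rule. When a product is differentiated to order at most $N$, call a factor receiving the largest order *high* and the others *low*. By Sobolev embedding on $K$, the low factors are bounded in $L^\infty(K)$ by their norms $|\cdot|_{N_0}$. In particular, while $|h|_{N_0}$ is small,
$$|F_0|_p+|F_1|_p\lesssim\epsilon t^{-3}+\epsilon t^{-2}|h|_p^+\qquad(p\le N). \tag{3.2}$$

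Lorentz fields commute with $S$ and are tangent to $t=r$, where $S=t\ell$. So (2.5) gives
$$|\partial^jDh_0|\lesssim\epsilon t^{-1-j},\qquad|(Dh_0)_{\ell\ell}|\lesssim\epsilon qt^{-2},\qquad|DW_0|\lesssim\epsilon t^{-2}. \tag{3.3}$$
These background terms are estimated using
$$\|t^{-2}\|+\|s^{-1}t^{-1}\|\lesssim1,\qquad\|t^{-3/2}\|\lesssim s^\sigma,\qquad\|q^{1/2}t^{-3}\|\lesssim s^{-1}. \tag{3.4}$$

### Null structure

Put $\underline\ell=\partial_t-\partial_r$. Let $T$ denote $\ell$, or a unit vector tangent to the spheres or to $K$. Derivatives along $\ell$ and the spheres are bounded by $|\bar\partial f|$. Let $|f|^{\rm reg}$ be the norm of all frame components of $f$ except $f_{\underline\ell\underline\ell}$. For $\partial f$, apply this to each $\partial_af$.

**Lemma 3.** *Put $G(f)=|\bar\partial f|+|(\partial f)_{\ell\ell}|$ and $G_1(f)=|\bar\partial f|+\sup_T|(\partial f)_{\ell T}|$. Pointwise on the product,*
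$$|f^{ab}\partial_a\partial_bf'|\lesssim|f_{\ell\ell}||\partial^2f'|+|f||\bar\partial\partial f'|, \tag{3.5}$$
$$|Q_2(\partial f,\partial f')|\lesssim|\partial f|^{\rm reg}|\partial f'|^{\rm reg}+G(f)|\partial f'|+|\partial f|G(f'), \tag{3.6}$$
$$|Q_2(\partial f,\partial f')|^{\rm reg}\lesssim G_1(f)|\partial f'|+|\partial f|G_1(f'). \tag{3.7}$$

*Proof.* For (3.5), expand in the frame.

Give a frame component the weight (number of $\underline\ell$'s) minus (number of $\ell$'s). Contraction with $\hat g^{-1}$ preserves total weight. In a component of $Q_2$ of weight $j\le2$, the terms without a $\bar\partial$ derivative have the form $(\underline\ell f)_X(\underline\ell f')_Y$. The weights of the index pairs $X,Y$ sum to $j-2\le0$.

If one pair is $\underline\ell\underline\ell$, the other must be $\ell\ell$. This gives (3.6). If $j\le1$, one pair has negative weight and so has the form $\ell T$. This gives (3.7). ∎

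### Estimates for the flat wave operator

In this subsection $f$ vanishes near $t-r=1$. We use the Sobolev inequality on hyperboloids ([LM]; see also [D, §2]):
$$t^{3/2}|f|\lesssim\sum_{m\le2}\|Z^mf\|_s. \tag{3.8}$$

**Lemma 4.** *Suppose $f$ has $C^1$ data of size $A$ at $s_0$, and $\|q^{1/2}\Box f\|\le As^{-1+\beta}$ with $\beta>0$. Then*
$$\big\|t^{-1/2}\big(|f|+|Sf|+(s/t)|Zf|\big)\big\|\lesssim_\beta As^\beta .$$

*Proof.* View $\psi=sf$ as a function of $\log s$ and of a point of the unit hyperboloid $\mathbb H^3$, whose volume form is $dx/(s^2t)$. Then
$$S^2\psi-(\Delta_{\mathbb H}+1)\psi=-s^3\Box f .$$
Since $-\Delta_{\mathbb H}\ge1$, the energy $X^2=\int_{\mathbb H^3}(|S\psi|^2+|\nabla_{\mathbb H}\psi|^2-|\psi|^2)$ dominates $\int|S\psi|^2$. It satisfies $dX/ds\le\|q^{1/2}\Box f\|$, so $X\lesssim As^\beta$.

Integrating $S\psi$ in $\log s$ gives the same bound for $\psi$ in $L^2(\mathbb H^3)$, and hence for $\nabla_{\mathbb H}\psi$. Finally, $|Z\psi|\lesssim(t/s)|\nabla_{\mathbb H}\psi|$. ∎

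**Lemma 5.** *Suppose $|f|+|\partial f|\le A$ for $s\le s_0+1$, and*
$$|\Box f|\le As^\beta t^{-5/2}q^{-1/2}+A't^{-2}q^{-3/2},\qquad\beta\ge0.$$
*Then $t|f|\lesssim As^\beta+A'\log(2\mu)$.*

*Proof.* Cut $f$ off near $s=s_0$. This adds a compactly supported source of size $O(A)$. The factor $s^\beta$ is largest at the tip of a backward cone. By positivity of the fundamental solution and the formula for radial solutions,
$$r|f|\lesssim\int_{t-r}^{t+r}\!\!\int_1^{t-r}\big(As^\beta b^{-3/2}a^{-1/2}+A'b^{-1}a^{-3/2}\big)\,da\,db\lesssim\frac rt\big(As^\beta+A'\log(2\mu)\big).\qquad∎$$

## 4. The bootstrap assumption

Define
$$e=\sum_{|D|\le N}\omega_D\Big(\frac st|\partial Dh|+|\underline\partial Dh|+\|Dv\|_{H^{N+1-|D|}(K)}+\frac s{t^{3/2}}|Du|\Big)+\sum_{|D|\le N-3}\omega_D\frac{|Du|+|SDu|}{t^{1/2}} .$$
Let $\delta=C_1\epsilon$, with $C_1$ large and $\delta$ small. Assume that on some interval $[s_0,s_*]$,
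$$\|e\|_s\le\delta s^\sigma. \tag{4.1}$$
We will improve $\delta$ to $\delta/2$. Implicit constants are independent of $C_1$ and $s_*$.

### Rough decay

Apply (3.8) to $Dv$ and its $K$-derivatives, to $t^{-1/2}D(u-h_0)$, and to $t^{-1/2}SD(u-h_0)$. With (3.1), this gives
$$|Du|+|SDu|\lesssim\delta t^{-1}s^\kappa\quad(|D|\le N-9),\qquad|v|_{N-9}\lesssim\delta t^{-3/2}s^\kappa, \tag{4.2}$$
$$|\partial Du|\lesssim\delta t^{-1}q^{-1}s^\kappa,\qquad|\bar\partial Du|\lesssim\delta t^{-2}s^\kappa\qquad(|D|\le N-12). \tag{4.3}$$
Next use $\mathcal Lv=\Box v+\Pi^\perp(\mathcal N-F_0)$. By (3.1) and (4.2),
$$|v|_{N-13}\lesssim\delta s^\kappa(qt^{-5/2}+t^{-2})\lesssim\delta s^\kappa\mu^{-1}t^{-3/2}. \tag{4.4}$$

Project the condition $W(h)=W_0$ onto one-forms parallel along $K$. By (2.1), for $|D|\le N-12$,
$$\partial^a(Du)_{ab}-\tfrac12\partial_b\operatorname{tr}Du=O(\delta t^{-2}s^\kappa),\qquad\partial^a(Du)_{aA}=O(\delta t^{-2}s^\kappa).$$
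After contraction with $T$, the only term not bounded by $|\bar\partial Du|$ is $-\frac12(\underline\ell Du)_{\ell T}$. Therefore
$$G_1(Du)\lesssim\delta t^{-2}s^\kappa,\qquad|(Du)_{\ell\ell}|\lesssim\delta qt^{-2}s^\kappa\qquad(|D|\le N-12). \tag{4.5}$$
For $r\ge t/2$, the second bound follows by integrating the first in $t$ from the boundary of $\mathcal C$, using (3.3). For $r\le t/2$ it follows from (4.2).

### Further $L^2$ bounds

**Lemma 6.** *The function*
$$\tilde e=e+\frac st|\partial h|_N+\Big(\frac s{t^{3/2}}+\frac1s\Big)|h|_N^++\sum_{|D|\le N}\omega_D\Big(G(Dh)+\frac{|(Dh)_{\ell\ell}|}q\Big)$$
*satisfies $\|\tilde e\|\lesssim\delta s^\sigma$. Moreover $|h|_N^+\le t^{3/4}\tilde e$.*

*Proof.* The last statement holds because $t^{-3/4}$ is the geometric mean of the two weights on $|h|_N^+$.

At fixed $x$, we have $\partial_s=(s/t)\partial_t$, and $t/s$ decreases in $s$. For $f$ vanishing near $t-r=1$, it follows that
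$$\|f\|_s\le\|f\|_{s_0}+\int_{s_0}^s\|\mu^{-1}\partial_tf\|\,ds',\qquad\|\mu f\|_s\le\|\mu f\|_{s_0}+\int_{s_0}^s\|\partial_tf\|\,ds'.$$
The first inequality, with $f=D(u-h_0)$, controls $s^{-1}|u|_N$. The remaining parts of the second and third terms of $\tilde e$ are bounded by $Ce$.

The $\ell$ component of (2.1) gives
$$\omega_D|(\partial Dh)_{\ell\ell}|\lesssim e+|h|_{N_0}|h|_N^++\epsilon t^{-2}.$$
This is controlled, since $|h|_{N_0}\lesssim\delta t^{-3/4}$.

Finally, apply the second inequality to $f=(D(u-h_0))_{\ell\ell}$, and use $\mu/s=1/q$ and (3.3). The contribution of $(Dv)_{\ell\ell}$ is bounded by $Ce$. ∎

## 5. Sharp decay

**Proposition 7.** *For $|D|\le N_0$,*
$$|\partial Du|^{\rm reg}\lesssim\delta t^{-1}q^{-3/4},\qquad|\bar\partial\partial Du|\lesssim\delta t^{-2}q^{-1/2}s^\kappa,\qquad|\partial^2Du^\flat|\lesssim\delta s^{-2}, \tag{5.1}$$
$$|v|_{N_0}\lesssim\delta t^{-3/2},\qquad|u|_{N_0}\lesssim\delta\mu^{1/3}t^{-1}\le\delta s^{-1},\qquad|u^\flat|_{N_0}\lesssim\delta t^{-1}, \tag{5.2}$$
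$$\omega_D|(Du)_{\ell\ell}|\lesssim\delta t^{-1}\quad\text{if }D\ne1. \tag{5.3}$$
*Also $|u|\lesssim\delta t^{-1}\log(2\mu)$.*

*Proof.* **Step 1: derivatives of $u$.** Let $|D|\le N-15$. The equation for $u$, with (4.2) and (4.3), gives $|\Box Du|\lesssim\delta t^{-2}q^{-1/2}s^\kappa$. By (3.1) and (4.3), the middle bound in (5.1) follows.

Combining that bound with (3.5) and (4.2)–(4.5), we get
$$|D(u^{ab}\partial_a\partial_bu)|+|D[\partial u,v]|\lesssim\delta^2t^{-3}q^{-1/2}s^\kappa. \tag{5.4}$$
By (3.7), (4.3) and (4.5),
$$|DQ_2(\partial u,\partial u)|^{\rm reg}\lesssim\delta^2t^{-3}q^{-1}s^\kappa. \tag{5.5}$$
So (2.7) gives $|\Box DU|^{\rm reg}\lesssim\delta t^{-3}s^\kappa$. Also $|U-u|_{N-11}\lesssim\delta^2t^{-5/2}s^\kappa$.

In $r\ge t/2$, use the identity
$$\ell\underline\ell(rf)=r^{-1}\Delta_{S^2}f-r\Box f$$
on Cartesian components. The frame is constant along $\ell$ and $\underline\ell$, so $|\ell\underline\ell(rDU)|^{\rm reg}\lesssim\delta t^{-2+\kappa}$. Integrate along $\ell$ from $r=t/2$ or from $s=s_0$. At the starting point $t\approx q$, so (4.2) and (4.3) give
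$$|\underline\ell(rDU)|^{\rm reg}\lesssim\delta q^{-1+\kappa}.$$
Together with (4.3), which also covers $r\le t/2$, this proves the first bound in (5.1) for $|D|\le N-15$.

All components of $u^\flat$ are regular, and $|\Box Du^\flat|\lesssim\delta t^{-5/2}s^\kappa$. For $|D|\le N-18$, (3.1) now gives $(q/t)|\partial^2Du^\flat|\lesssim\delta t^{-2}$. This is the last bound in (5.1).

Finally, (3.6) gives
$$|DQ_2(\partial u,\partial u)|\lesssim\delta^2t^{-2}q^{-3/2}. \tag{5.6}$$

For the next two steps, let $P$ be the supremum of
$$t^{3/2}|v|_{N_0}+t\mu^{-1/3}|u|_{N_0}$$
up to a given hyperboloid. We show that $P\le1$ implies $P\lesssim\delta+P^2$. Continuity then gives $P\lesssim\delta$.

**Step 2: the massive part.** Let $|D|\le N_0$, and let $m$ be the number of Lorentz fields in $D$. We have $|w-v|_{N-9}\lesssim\delta^2t^{-2}s^\kappa$, so $w$ satisfies the same rough bounds as $v$.

Fix a ray through the origin. Along it $\mu$ is constant. Write $'=s^{-1}S$ for $d/ds$ on the ray, and put
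$$y=t^{3/2}Dw,\qquad s_1=\max(s_0,\mu^{20}).$$
Note that $|f'|\lesssim|\partial f|+|Zf|$. For $s\le s_1$, (4.4) therefore gives $|y'|+\|y\|_{H^1(K)}\lesssim\delta$.

Now let $s\ge s_1$, so that $\mu\le s^{1/20}$. Put $\nu_a=-x_a/s$, which is constant on the ray. The identity $s^2\partial_a=-x_aS+x^b(x_a\partial_b-x_b\partial_a)$ gives
$$\partial_af=\nu_af'+O(\mu s^{-1}|Zf|),\qquad\partial_a\partial_bf=\nu_a\nu_bf''+O(\mu^3s^{-1}|Z\partial f|).$$
Also
$$\Box f=-s^{-3/2}(s^{3/2}f)''+s^{-2}\big(\tfrac34+\Delta_{\mathbb H}\big)f,$$
where $\Delta_{\mathbb H}$ is a constant-coefficient quadratic expression in the $Z$.

Apply $D$ to (2.8). The right side is $O(\delta s^{-3+\kappa})$. So is each commutator term in which a translation falls on $u$.

In the other commutator terms, at least one Lorentz field falls on $u$. The factor $w$ then has order at most $|D|-3+2$. These terms occur only if $m\ge1$, and they are bounded by
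$$Cs^{\sigma m}|u|_{N_0}|w|_{N_0}\lesssim(P+\delta)^2s^{-1+\sigma m}t^{-3/2}.$$

Put $\zeta=u^{ab}\nu_a\nu_b$ and $\xi^A=u^{aA}\nu_a$. Using (4.2) for the errors in the preceding identities, we obtain
$$(1+\zeta)y''+2\nabla_\xi y'+\mathcal Ly+\Pi^\perp B(u)y=O(\Theta)\quad\text{in }L^2(K), \tag{5.7}$$
where
$$\Theta=\delta s^{-5/4}+\mathbf 1_{m\ge1}(P+\delta)^2s^{-1+\sigma m}.$$

With $B=B(u)$ and $J=J(u)$, define
$$I=((1+\zeta+J)y',y')+((\mathcal L+B+J\mathcal L)y,y).$$
Since $y\in V_0^\perp$ and $u,\zeta$ are small, $I\approx|y'|^2+\|y\|_{H^1(K)}^2$. Both operators in $I$ are symmetric by Lemma 2(b). Moreover $(\nabla_\xi y',y')=0$ and $(\Pi By,y')=0$. Hence
$$|I'|\lesssim\big(\Theta+|u|\,|y''+\mathcal Ly|\big)I^{1/2}+\mu^2|u'|\,I .$$

By (4.2), $|u'|\lesssim\delta s^{-2+\kappa}$ and $\|y\|_{H^2(K)}+\|y'\|_{H^1(K)}\lesssim\delta s^\kappa$. Equation (5.7) then gives $|y''+\mathcal Ly|\lesssim\Theta+\delta\mu^2s^{-1+\kappa}$. It follows that $|I'|\lesssim\Theta I^{1/2}$. Integrating from $s_1$,
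$$t^{3/2}\|Dv\|_{H^1(K)}\lesssim(\delta+P^2)s^{\sigma m}\qquad(|D|\le N_0).$$

For $|D|+j+2\le N_0$, ellipticity and the equation for $v$ give
$$\|Dv\|_{H^{j+2}(K)}\lesssim\|\partial^2Dv\|_{H^j(K)}+\delta t^{-2}s^\kappa .$$
Iterating, we find $t^{3/2}|v|_{N_0}\lesssim\delta+P^2$.

**Step 3: the massless part.** If $D$ contains a translation, (4.3) gives $|Du|\lesssim\delta\mu^{1/3}t^{-1}$. In that case (5.1) also gives $|Du|^{\rm reg}\lesssim\delta t^{-1}$.

Otherwise $|D|\le N_0-2$. The definition of $P$ and (3.2) then give
$$|D([v,v]+[h,h,h]+F_1)|\lesssim(\delta+P^2)s^{\sigma m}\mu t^{-3}.$$
Note that $\mu t^{-3}=t^{-5/2}q^{-1/2}$. Apply Lemma 5 to $D(U-h_0)$, using (5.4)–(5.6):
$$t|Du|\lesssim(\delta+P^2)s^{\sigma m}+\delta\log(2\mu),\qquad t|Du^\flat|\lesssim(\delta+P^2)s^{\sigma m}.$$

Thus $P\lesssim\delta+P^2$, and so $P\lesssim\delta$. All the claims follow. For (5.3), use $\log(2\mu)\lesssim s^{\sigma m}$ when $m\ge1$. ∎

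## 6. Closing the bootstrap

### The nonlinear terms

Define
$$\mathcal E_D=\begin{cases}D\mathcal N-H^{\alpha\beta}\nabla_\alpha\nabla_\beta Dh,&|D|=N,\\ \Pi D\mathcal N+u^{ab}\partial_a\partial_bDu,&|D|<N.\end{cases}$$

**Lemma 8.** $\omega_D|\mathcal E_D|\lesssim\delta s^{-1}\tilde e$.

*Proof.* Expand by the Leibniz rule. We suppress the weights $\omega$, which distribute over the factors. The principal term has been removed at order $N$, so every high factor is bounded by $|h|_N^+$.

In cubic terms, and in quadratic terms whose low factor comes from $v$, the coefficient of the high factor is $O(\delta t^{-3/2})$. These terms are acceptable because $t^{-3/2}|h|_N^+\le s^{-1}\tilde e$.

It remains to treat the terms of (2.3) with low factor $D_1u$ and high factor $D_2h$.

*(i) The term $Q_2(\partial D_1u,\partial D_2h)$.* By (3.6), (4.3), (4.5) and (5.1), it is bounded by a constant times
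$$\delta t^{-1}q^{-3/4}|\partial D_2h|+\delta s^{-2+\kappa}G(D_2h)\lesssim\delta q^{-1/2}s^{-1}\tilde e .$$

*(ii) The term $(D_2h)^{ab}\partial_a\partial_bD_1u$.* By Lemma 6,
$$|(D_2h)_{\ell\ell}|\lesssim\min(q,t^{3/4})\,\tilde e\le q^{1/2}t^{3/8}\tilde e.$$
By (5.1), $|\partial^2D_1u|\lesssim\delta t^{-1}q^{-3/2}s^\kappa$. So (3.5) bounds the term by a constant times
$$\delta s^\kappa\big(t^{-5/8}q^{-1}+t^{-5/4}q^{-1/2}\big)\tilde e\lesssim\delta q^{-1/2}s^{-1}\tilde e .$$

*(iii) The term $(D_1u)^{ab}\partial_a\partial_bD_2h$.* The case $D_1=1$ has been subtracted. For $|D|<N$, this uses $\Pi(u^{ab}\partial_a\partial_bDv)=0$. Thus $|D_2|\le N-1$, and (3.5), (5.2) and (5.3) give the bound
$$\delta t^{-1}|\partial^2D_2h|+\delta s^{-1}|\bar\partial\partial D_2h|\lesssim\delta s^{-1}\tilde e .$$

*(iv) The terms $Q_0,Q_1$ with high factor from $v$.* By Lemma 2(b), $Q_1(u,\partial Dv)$ belongs to the principal term removed when $|D|=N$. Every remaining high factor is bounded by some $\|D'v\|_{H^{N+1-|D'|}(K)}$ with $|D'|\le N$, hence by $e$. The low factor is $O(\delta/s)$ by (5.2).

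*(v) The terms $Q_0,Q_1$ with two zero modes.* For $|D|<N$, they are annihilated by $\Pi$. For $|D|=N$, they involve only $u^\flat$, and $D$ contains at least two translations. If one falls on the high factor, (5.2) gives the bound $\delta t^{-1}|\partial u|_N$. Otherwise two fall on the low factor, and (5.1) gives $\delta s^{-2}|u|_N$. Both are $O(\delta s^{-1}\tilde e)$. ∎

Put $\delta_*=(\epsilon\delta)^{1/2}+\delta^{3/2}$. We now bound each part of $\|e\|$ by $C\delta_*s^\sigma$.

### Energy estimates

We use two kinds of unknowns:

- For $|D|=N$, let $\psi=D(h-h_0)$, $\mathsf H=H$, and $\langle\psi\rangle=(s/t)|\nabla\psi|+|\underline\partial\psi|$.
- For $|D|<N$, let $\psi=D(u-h_0)$, $\mathsf H=-u^{ab}\partial_a\otimes\partial_b$, and $\langle\psi\rangle=(s/t)|\partial\psi|+|\underline\partial\psi|$.

Let $\beta=\sigma(m+1)$, where $m$ counts the Lorentz fields in $D$. In both cases $\|\langle\psi\rangle\|\lesssim\delta s^\beta$. In the first case, $\nabla_KDu$ is controlled because $D$ contains a translation.

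Set $f=(\Box-\mathcal L+\mathsf H^{\alpha\gamma}\nabla_\alpha\nabla_\gamma)\psi$. Lemmas 6 and 8 and (3.2)–(3.4) give
$$\|f\|\lesssim(\epsilon+\delta^2)s^{-1+\beta}. \tag{6.1}$$

Multiply the equation by $\partial_t\psi$ and integrate between hyperboloids, using $dt\,dx=(s/t)\,ds\,dx$. The unperturbed flux is half of
$$E(s)=\int\Big((s/t)^2|\partial_t\psi|^2+|\underline\partial\psi|^2+(\mathcal L\psi,\psi)\Big)dx .$$
With $\theta=dt-(x^i/t)dx^i$, the additional boundary terms are multiples of
$$\mathsf H^{\alpha\gamma}\theta_\alpha\nabla_\gamma\psi\cdot\partial_t\psi,\qquad\mathsf H^{\alpha\gamma}\nabla_\alpha\psi\cdot\nabla_\gamma\psi .$$
The additional bulk terms are multiples of
$$\nabla_\alpha\mathsf H^{\alpha\gamma}\nabla_\gamma\psi\cdot\partial_t\psi,\qquad\partial_t\mathsf H^{\alpha\gamma}\nabla_\alpha\psi\cdot\nabla_\gamma\psi .$$

By (5.2), the tensor $H+u^{ab}\partial_a\otimes\partial_b$ and its gradient are $O(\delta/t)$. This part contributes $O(\delta t^{-1}|\nabla\psi|^2)$ to both kinds of terms. Expanding in the null frame, the part $u^{ab}$ contributes, up to constants, at most
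$$|u_{\ell\ell}||\partial\psi|^2+|u||\bar\partial\psi||\partial\psi|\quad\text{on the boundary},$$
$$|\partial u|^{\rm reg}|\partial\psi|^2+|\partial u||\bar\partial\psi||\partial\psi|\quad\text{in the bulk}.$$
By (4.3), (4.5) and Proposition 7, the boundary terms are $O(\delta\langle\psi\rangle^2)$. The bulk terms, multiplied by $s/t$, are $O(\delta s^{-1}\langle\psi\rangle^2)$. Hence
$$E(s)\lesssim\epsilon^2+\delta^3s^{2\beta}+\int_{s_0}^s\Big(\|f\|\,\|\langle\psi\rangle\|+\frac\delta{s'}\|\langle\psi\rangle\|^2\Big)ds'\lesssim\delta_*^2s^{2\beta}. \tag{6.2}$$
This controls the first three terms of $e$ for $|D|=N$. For $|D|<N$, it controls the $u$-part of the first two.

### The remaining massive terms

For $|D|\le N-1$, ellipticity gives
$$\omega_D\|Dv\|_{H^{N+1-|D|}(K)}\lesssim\omega_D\|\Box Dv\|_{H^{N-1-|D|}(K)}+|\mathcal N-F_0|_{N-1}.$$
The last term is $O(\delta\tilde e+\epsilon t^{-3})$, because $|h|_{N_0}\lesssim\delta/s$.

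If $|D|=N-1$, then $|\Box Dv|\lesssim|\bar\partial\partial Dh|$, which is controlled by (6.2). If $|D|\le N-2$, the first term on the right is bounded by the left side with $\partial^2D$ in place of $D$. Downward induction gives the bound $C\delta_*s^\sigma$ for all these terms. It also controls $|\partial Dv|$ for $|D|<N$.

### The scaling estimate

We claim that
$$\|q^{1/2}\omega_D\Box D(U-h_0)\|\lesssim(\epsilon+\delta^2)s^{-1+\sigma}\qquad(|D|\le N-3). \tag{6.3}$$
Expand (2.7). Cases (i) and (ii) of Lemma 8 already have the required factor $q^{-1/2}$. By (4.3) and (5.2),
$$q^{1/2}\omega_D\big|D\big([\partial u,v]+[v,v]+[h,h,h]\big)\big|\lesssim\delta\big(s^{-1}|v|_N+t^{-1}|\partial u|_N+t^{-3/2}|h|_N\big)\lesssim\delta s^{-1}\tilde e .$$
The terms $F_1$ and $\Box h_0$ are handled by (3.2)–(3.4).

There remains $(D_1u)^{ab}\partial_a\partial_bD_2u$, with $D_1$ low and possibly trivial, and $|D_2|\le N-3$. By (3.5), (4.2) and (4.5),
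$$|(D_1u)^{ab}\partial_a\partial_bD_2u|\lesssim\delta t^{-1}s^\kappa|\bar\partial\partial D_2u|. \tag{6.4}$$
The case $D_1=1$ of (6.4), together with (4.1) and (6.1), gives $\|\Box D_2u\|\lesssim\delta s^{-1+\kappa}$. Then (3.1) yields
$$\|\bar\partial\partial D_2u\|\lesssim\|\Box D_2u\|+s^\kappa\big\|t^{-1}|\partial u|_N\big\|\lesssim\delta s^{-1+\kappa}.$$
Since $q^{1/2}t^{-1}\le s^{-1/2}$, the term (6.4) contributes $O(\delta^2s^{-3/2+\kappa})$. This proves (6.3).

Apply Lemma 4 to $D(U-h_0)$. To return from $U$ to $u$, use $|Sf|+|Zf|\lesssim t|\partial f|+|f|$ and
$$t^{1/2}|U-u|_{N-2}\lesssim\delta|v|_N+\delta t^{-1}|u|_N\lesssim\delta\tilde e .$$
We obtain
$$\big\|\omega_Dt^{-1/2}\big(|Du|+|SDu|+(s/t)|ZDu|\big)\big\|\lesssim(\epsilon+\delta^2)s^\sigma\qquad(|D|\le N-3).$$
This controls the last sum in $e$. It also controls $st^{-3/2}|Du|$ for all words of order at most $N$ without translations. For words with a translation, that term is controlled by (6.2).

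Altogether, $\|e\|\le C\delta_*s^\sigma$. Choose $C_1$ large and then $\epsilon$ small, so that $C\delta_*\le\delta/2$. This improves (4.1).

By (4.5) and (5.2), $g^{-1}(\theta,\theta)=-(s/t)^2(1+O(\delta))$, so the hyperboloids stay spacelike. The solution therefore continues to all of $\mathcal C$. Proposition 7 and (2.5) give the decay stated in the Theorem.

## 7. Geodesic completeness

Since $h$ is uniformly small, $t$ is a time function and causal curves have bounded speed in $\mathbb R^3\times K$. So the level sets of $t$ are Cauchy, and $t\to\infty$ along every future-inextendible causal geodesic $\gamma$.

Put $\mathsf E=-g(\dot\gamma,\partial_t)\approx\dot t$. Then $\dot{\mathsf E}=-\frac12(\partial_th)(\dot\gamma,\dot\gamma)$. Let $\rho=t-r$ along $\gamma$. The $\underline\ell$ coefficient of $\dot\gamma$ is $\dot\rho/2$. By (2.5), (4.3) and Proposition 7,
$$\Big|\frac{d\log\mathsf E}{dt}\Big|\lesssim\frac\delta t+\delta t^{-1/2}(1+|\rho|)^{-5/4}\Big|\frac{d\rho}{dt}\Big| .$$

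Causality gives $d\rho/dt\ge-Ct^{-3/4}$, so $|d\rho/dt|\le d\rho/dt+2Ct^{-3/4}$. The function $(1+|\rho|)^{-5/4}$ has a bounded primitive. Integration by parts then shows that the last term has bounded integral in $t$.

Hence $\mathsf E\lesssim_\gamma t^{C\delta}$, and the affine length, comparable to $\int dt/\mathsf E$, is infinite. The hypotheses are invariant under time reversal, so the same holds to the past. This proves the Theorem for $n=3$.

## 8. Dimensions $n\ge4$

Take $M=0$ in the construction of $h_0$. Then $h_0=O(\epsilon t^{2-n})$ and $W_0=O(\epsilon t^{1-n})$, and $t^{-n}$ replaces $t^{-3}$ in (3.2). In place of (3.4), the background terms are estimated by
$$\|t^{3/2-n}\|+\|q^{-1}t^{2-n}\|\lesssim1,\qquad\|q^{1/2}t^{-n}\|\lesssim s^{-1}.$$

Lemmas 1–3 are unchanged. Lemma 4 has the same statement and proof, with $\psi=s^{(n-1)/2}f$, volume form $dx/(s^{n-1}t)$, and $-\Delta_{\mathbb H}\ge(n-1)^2/4$.

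The Sobolev inequality (3.8) now has weight $t^{n/2}$ and uses $m_n=\lfloor n/2\rfloor+1$ Lorentz fields. Put $N_0=N-3m_n-15$, and take $N\equiv2\pmod3$ so large that $N_0\ge N/2+d+4$. The bootstrap assumption gives, for $|D|\le N_0+3$,
$$|Du|+q|\partial Du|+t|\bar\partial Du|\lesssim\delta t^{-(n-1)/2}s^\kappa,\qquad|v|_{N_0+3}\lesssim\delta t^{-n/2}s^\kappa .$$

These bounds are better than (4.2) and (4.3) by at least a factor $t^{-1/2}$. They imply every bound in Proposition 7 directly, so Lemma 5 and the proof in Section 5 are not needed. Estimate (4.5) for $|D|\le N_0$, Lemma 6, and Sections 6 and 7 follow as before. This completes the proof of the Theorem. ∎
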